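# The Broad Specific Heat Peak of a Dipolar Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the square lattice Ising ferromagnet with exchange $J$ and antiferromagnetic dipolar coupling $g$. Simulations show a broad maximum of the specific heat, and it has been argued numerically that this is not a phase transition. We treat the question rigorously for small $g/J$, in the thermodynamic limit and without truncating the interaction. We prove that the specific heat, smoothed over a temperature interval $o(g)$, follows Onsager's logarithmic peak displaced to $T_*=(J-\kappa g)/K_c$. The constant $\kappa\ge2$ is given by critical Ising correlations. We also prove that the free energy is analytic, and the periodic Gibbs state unique, at every temperature above $T_*+o(g)$. This range contains the Onsager temperature. It extends up the peak until the smoothed specific heat is within $O(1)$ of its maximum, which is of order $\ln(J/g)$. Analyticity at the very top of the peak remains open.

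## 1. Introduction

Ultrathin films with perpendicular magnetization are commonly described by an Ising ferromagnet with a competing $r^{-3}$ interaction. Its simulated specific heat has a sharp peak at a temperature $T_1$, where the stripes melt, and a broad maximum at a higher temperature $T_2$ [2, 3]. Casartelli, Dall'Asta, Rastelli and Regina [1] studied the geometry of the clusters on lattices up to $64\times64$ and concluded that $T_2$ is not a transition. Finite lattices cannot establish analyticity, and they do not determine how the peak depends on the couplings.

Rigorous work on this model has mostly concerned ground states [4]. At positive temperature, Biskup, Chayes and Kivelson [5] proved that there is no spontaneous magnetization. Uniqueness of the Gibbs state follows at high temperature from Dobrushin's condition, or by comparison with the ferromagnet whose couplings are the absolute values of the given ones [6]. That comparison reverses the sign of the distant dipolar couplings, so it cannot locate the peak.

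Near the Onsager point, weak perturbations of *finite range* have been controlled by Giuliani, Greenblatt and Mastropietro [7] and recently in [8]. These results do not cover the dipolar tail, which is a relevant perturbation and destroys the Ising critical point [9].

We show that the dipolar interaction nevertheless acts as a shift of the exchange constant, up to lengths slightly larger than $J/g$. This is enough to locate the peak to first order in $g$, and to exclude transitions on its high temperature side with the same precision.

Two ideas are borrowed. The reduction of a product of spins to a multiple of the energy density goes back to Kadanoff and Ceva [10]. A form of it that is uniform in the boundary conditions at $K_c$ is proved in [8], where conditional averages are also used to remove small scales. Our Lemmas 2 and 3 are close to that estimate, and we prove them by a different method in the form needed here. The use of coupling from the past to build a cluster expansion is due to Ott [11]. The longer technical proofs are in the Appendix.

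## 2. The Model

The spins $\sigma_x=\pm1$ occupy $\mathbb Z^2$, and

$$
\mathcal H=-J\sum_{\langle x,y\rangle}\sigma_x\sigma_y+g\sum_{x\ne y}\frac{\sigma_x\sigma_y}{|x-y|^3},\qquad J,g>0, \tag{1}
$$

where the second sum runs over ordered pairs. Put $\gamma=g/J$. Let $p(K,\lambda)$ be the limit of $\ln Z$ per site when $J/T=K$ and $g/T=\lambda$. It is a convex function. Onsager's function $p_0(K)=p(K,0)$ is $C^1$, and near $K_c=\frac12\ln(1+\sqrt2)$ it satisfies $p_0''(K)=-\frac8\pi\ln|K-K_c|+O(1)$ [12].

Let $\|\cdot\|$ be the maximum norm, $B_R(x)=\{y:\|y-x\|\le R\}$ and $B_R=B_R(0)$. For the *nearest neighbor* model at coupling $K$, we write $\langle\cdot\rangle$ for the average in the symmetric mixture $\nu$ of the plus and minus states. The average in $B_R$ with boundary condition $\tau$ is $\langle\cdot\rangle_R^\tau$. The energy density is $\varepsilon_x=\frac14\sum_{|y-x|=1}\sigma_x\sigma_y$.

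At $K=K_c$ define

$$
c(z)=\lim_{R\to\infty}\frac{\langle\sigma_0\sigma_z\rangle_R^+-\langle\sigma_0\sigma_z\rangle}{\langle\varepsilon_0\rangle_R^+-\langle\varepsilon_0\rangle},\qquad
\kappa=\frac12\sum_{z\ne0}\frac{c(z)}{|z|^3},\qquad T_*=\frac{J-\kappa g}{K_c}. \tag{2}
$$

Lemma 3 shows that the limit exists and that $2\le\kappa<\infty$.

With $P(\beta)=p(\beta J,\beta g)$ and $\beta=1/T$, the smoothed specific heat is

$$
C_\delta(T)=\delta^{-2}\big[P((1+\delta)\beta)+P((1-\delta)\beta)-2P(\beta)\big].
$$

This is a triangular average of $\beta^2P''$ over a window of relative width $\delta$, and it includes any latent heat. The same quantity for the nearest neighbor model at coupling $K$ is denoted $C^0_\delta(K)$.

## 3. Conditional Averages

This section concerns only the nearest neighbor model. The notation $A\lesssim B$ means $A\le CB$ with an absolute constant. We fix the following exponents, without trying to optimize them:

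$$
a=10^{-5},\qquad b=a/100,\qquad \omega=b/10,\qquad \eta=\omega/100 .
$$

Let $E_R^x$ be the conditional expectation given the spins outside $B_R(x)$, and let $E_R=E_R^0$. For $f$ supported in $B_R$, put $\operatorname{osc}_Rf=\sup E_Rf-\inf E_Rf$. This is nonincreasing in $R$. A function is *even* if it is invariant under the global spin flip.

We use the following known facts.

- **(I1)** At $K_c$, $\langle\sigma_0\rangle_R^+\lesssim R^{-1/8}$ and $\langle\sigma_0\sigma_z\rangle\asymp|z|^{-1/4}$ [12, 13]. Also $\langle\varepsilon_0\rangle_R^+-\langle\varepsilon_0\rangle\asymp1/R$ [14].
- **(I2)** In the critical FK representation $\phi$, primal and dual crossings of rectangles of fixed shape have probability bounded below, for all boundary conditions. Consequently, a boundary condition at macroscopic distance changes probabilities by a bounded factor [13].
- **(I3)** If $2r\le R$, and the FK events $A$ and $A'$ lie in $B_r$ and outside $B_R$ respectively, then $|\phi(A\cap A')-\phi(A)\phi(A')|\lesssim(r/R)\phi(A)\phi(A')$. Moreover, the annulus between the two boxes is crossed by two distinct clusters with probability $\lesssim r/R$. These are parts (ii), (iv) and (v) of Theorem 1.6 in [15], combined with the rate $1/R$ of [14] and the quasi-multiplicativity of arm events [16].
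- **(I4)** For $0\le K<K_c$, $\langle\sigma_0\rangle_R^+\lesssim R\,e^{-(K_c-K)R}$. This follows from the GHS inequality and the exact correlation length [12].

Changing $K$ by $t$ changes $E_Rf$ by at most

$$
C\|f\|_\infty|t|R^2. \tag{3}
$$

Applying this in the box of radius $R^{2/5}$, and using monotonicity, we get

$$
|E_R\sigma_0|\lesssim R^{-1/20}\qquad\text{for }0\le K\le K_c+1/R. \tag{4}
$$

Let $\|X\|_\psi$ be the least $s$ such that $\mathbb Ee^{tX}\le e^{t^2s^2/2}$ for all real $t$. By Hölder's inequality it satisfies the triangle inequality.

**Lemma 1.** *Let $A$ be finite, $\rho\ge1$ and $s\ge2\rho$. For $x\in A$, suppose that $E_\rho^xw_x=0$ and that $w_x$ depends only on the spins in $B_{\rho+1}(x)$ and in $B_{2s}(x)\setminus B_s(x)$. Then*

$$
\Big\|\sum_{x\in A}w_x\Big\|_\psi\lesssim\rho\,|A|^{1/2}\max_x\|w_x\|_\infty .
$$

*This holds under $\nu$, and under any boundary condition in a volume containing the boxes $B_\rho(x)$.*

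*Proof.* Divide $A$ into $O(\rho^2)$ classes, so that two points of one class are at distance at least $2\rho+3$, and this distance is either at most $s/2$ or at least $3s$. Condition on the exterior of all the boxes $B_\rho(x)$ of one class. The corresponding $w_x$ become independent and centered, so Hoeffding's inequality applies. Now add the classes and use the Cauchy–Schwarz inequality. ∎

The next two lemmas are proved in the Appendix.

**Lemma 2.** *If $0\le K\le K_c+1/R$ and $f$ is even and supported in $B_r$, with $1\le r\le R$, then $\operatorname{osc}_Rf\lesssim\|f\|_\infty\,rR^{-1+a}$.*

**Lemma 3.** *The limit $c(z)$ exists. It satisfies $0\le c(z)\lesssim|z|^{4/5}$, and $c(z)=1$ for $|z|=1$. Put $F_z(x)=\sigma_x\sigma_{x+z}-c(z)\varepsilon_x$. At $K=K_c$,*

$$
\operatorname{osc}_RF_z(0)\lesssim|z|^{20}R^{-6/5}\qquad(R\ge\|z\|).
$$

We now split the dipolar interaction into scales. Set $\Phi_0=\Psi_0=0$ and, for $k\ge1$,

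$$
\Phi_k(x)=\sum_{0<\|z\|\le2^{k-1}}\frac{F_z(x)}{|z|^3},\qquad \Psi_k(x)=E^x_{2^k}\Phi_k(x),\qquad V_k=\Phi_k-\Phi_{k-1}+\Psi_{k-1}-\Psi_k .
$$

Then $\Phi_n=\sum_{k\le n}V_k+\Psi_n$. The function $V_k(x)$ is even, depends only on the spins in $B_{2^k+1}(x)$, and satisfies $E^x_{2^k}V_k(x)=0$.

**Lemma 4.** *Let $0\le K\le K_c+2^{-k}$. Then*

$$
\sup\Psi_k-\inf\Psi_k\lesssim2^{-k(1+a)},\qquad\|V_k\|_\infty\lesssim2^{-k/5},\qquad\Big\|\sum_{x\in A}\pm V_k(x)\Big\|_\psi\lesssim2^{-ak}|A|^{1/2}.
$$

*The last bound holds for any signs, under $\nu$ or in any volume containing the boxes $B_{2^k}(x)$.*

*Proof.* Put $R=2^k$, which we may assume large. If $K<K_c-R^{-1/2}$, the first bound follows from (I4) by the monotone coupling of boundary conditions. So assume $|K-K_c|\le R^{-1/2}$.

Condition first on the exterior of the two boxes of radius $\|z\|/3$ around $0$ and $z$. By (4), this replaces $\sigma_0\sigma_z$ by an even function on $B_{2\|z\|}$ of size $O(|z|^{-1/10})$. Lemma 2 then gives $\operatorname{osc}_RF_z\lesssim|z|^{9/10}R^{-1+a}$. Hence the terms with $|z|>R^{1/1000}$ contribute $O(R^{-1-9a})$.

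For the other terms take $R_1=\lfloor R^{1/8}\rfloor$. Lemma 3 and (3) give $\operatorname{osc}_{R_1}F_z\lesssim|z|^{20}R_1^{-6/5}$. Apply Lemma 2 to $E_{R_1}F_z$ minus a constant, to obtain $\operatorname{osc}_RF_z\lesssim|z|^{20}R^{-1+a-1/40}$. These terms contribute $O(R^{-1+a-0.006})$. This proves the first bound.

Next write $\Phi_k(x)-\Phi_{k-1}(x)=\sigma_xh_x-\kappa^{(k)}\varepsilon_x$. Here $\kappa^{(k)}\lesssim2^{-k/5}$ and $|h_x|\lesssim2^{-k}$, and $h_x$ depends only on the spins in $B_{R/2}(x)\setminus B_{R/4}(x)$. With $\rho=\lfloor2^{k/2}\rfloor$ and $m_x=E^x_\rho\sigma_x$,

$$
V_k(x)=(\sigma_x-m_x)h_x+(1-E_R^x)(m_xh_x)-\kappa^{(k)}(1-E_R^x)\varepsilon_x+(1-E^x_R)\Psi_{k-1}(x).
$$

The bound on $\|V_k\|_\infty$ follows. For the last bound, apply Lemma 1 to each of the four terms. Apart from the factor $|A|^{1/2}$:

- The first term gives $\rho2^{-k}$.
- The second gives $\rho^{-1/20}$, by (4).
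- In the third, telescope $\varepsilon_x$ over the radii $2^i$, $i\le k$. By Lemma 2 it gives $2^{-k/5}\sum_{i\le k}2^{ai}$.
- The fourth gives $2^{-ak}$. ∎

## 4. Results

There is an absolute constant $\gamma_0>0$ such that the following theorems hold for $0<\gamma\le\gamma_0$.

**Theorem 1.** *If $T\ge(1+\gamma^{1+\eta})T_*$, the free energy of (1) is real analytic in the temperature and in an external field, in a neighborhood of $(T,0)$. At such a temperature and zero field there is exactly one periodic Gibbs state.*

**Theorem 2.** *If $|T/T_*-1|\le\gamma^{1-\eta}$ and $\gamma^{1+\eta}\le\delta\le\gamma^{1-\eta}$, then*

$$
C_\delta(T)=C_\delta^0(K_cT_*/T)+O(\gamma^\eta)=\frac{8K_c^2}{\pi}\ln\frac1{\max\{\delta,\,|T/T_*-1|\}}+O(1).
$$

Take $\delta=\gamma^{1+\eta}$. The maximum of $C_\delta$ in this window is then $\frac{8K_c^2}{\pi}(1+\eta)\ln(J/g)+O(1)$, and it is attained within $O(g\gamma^\eta)$ of $T_*$. At the lower end of the range of Theorem 1, $C_\delta$ is already within $O(1)$ of this maximum.

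The obstacle to a direct expansion is microscopic noise. On a region of side $J/g$, the dipolar energy divided by $T$ fluctuates by an amount of order one, even after the shift of $J$. We first absorb this noise into the reference measure.

### Removal of the noise

Let $\ell=2^n$ be large, let $0\le K\le K_c+1/\ell$, and let $\mu$ be real with $|\mu|\ell$ below a small absolute constant. Put

$$
\kappa_\ell=\frac12\sum_{0<\|z\|\le\ell/2}\frac{c(z)}{|z|^3},\qquad \zeta=|\mu|\ell^{1-b}+|\mu\ell|^3 .
$$

Note that $0\le\kappa-\kappa_\ell\lesssim\ell^{-1/5}$. Call a pair of sites *long* if $\|x-y\|>\ell/2$. The Boltzmann exponent at couplings $(K+\kappa_\ell\mu,\mu)$ is

$$
K\sum_{\langle x,y\rangle}\sigma_x\sigma_y-\mu\sum_x\Phi_n(x)-\mu\sum_{\rm long}\frac{\sigma_x\sigma_y}{|x-y|^3}. \tag{5}
$$

Partition the lattice into $\ell\times\ell$ tiles $Q$. The left and bottom sides of the tiles form the *grid*, and $Q^\circ$ is the rest of $Q$. Let $n_0=\lfloor n/100\rfloor$ and $\rho=2^{n_0}$, and define

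$$
G_x=\sum_{k\le n_0}V_k(x)=\Phi_{n_0}(x)-\Psi_{n_0}(x),\qquad X_Q=-\mu\!\!\sum_{x:\,B_\rho(x)\subset Q^\circ}\!\!G_x,\qquad U_Q=\ln\langle e^{X_Q}\mid\text{grid}\rangle .
$$

Let $\tilde\nu$ be the following measure. The grid spins have their law under $\nu$. Given these, the sets $Q^\circ$ are independent, and each has density $e^{X_Q-U_Q}$ relative to its conditional law under $\nu$. We write $\tilde{\mathbb E}$ for the expectation under $\tilde\nu$.

Put $m(K)=-\langle\Phi_n(0)\rangle$ and $v(K)=\sum_z\langle G_0G_z\rangle$, and define

$$
Y_Q=-\mu\sum_{x\in Q}\big(\Phi_n(x)-\langle\Phi_n\rangle\big)-X_Q+U_Q-\tfrac12\mu^2\ell^2v(K).
$$

For a large square $\Lambda$ made of tiles, let

$$
\Xi_\Lambda=\tilde{\mathbb E}\exp\Big(\sum_{Q\subset\Lambda}Y_Q-\mu\sum_{\text{long pairs in }\Lambda}\frac{\sigma_x\sigma_y}{|x-y|^3}\Big).
$$

Boundary terms contribute $o(|\Lambda|)$ to the logarithm. Hence (5) gives

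$$
p(K+\kappa_\ell\mu,\mu)=p_0(K)+\mu m(K)+\tfrac12\mu^2v(K)+\lim_\Lambda|\Lambda|^{-1}\ln\Xi_\Lambda . \tag{6}
$$

To control the long pairs, divide each tile into squares $q$ of side $s=2^{\lfloor n/2\rfloor}$, and set

$$
Z_Q=\frac{|\mu|}{\ell}\sum_{q\subset Q}\Big|\sum_{x\in q}\sigma_x\Big|+|\mu|s,\qquad W_Q=|Y_Q|+Z_Q .
$$

If $|h_x|\le A/\ell$ and $|h_x-h_y|\le A\|x-y\|/\ell^2$ on $Q$, then freezing $h$ on each $q$ gives

$$
\Big|\mu\sum_{x\in Q}\sigma_xh_x\Big|\le AZ_Q . \tag{7}
$$

The field that any set of spins produces through long pairs satisfies these conditions with $A\lesssim1$. The cutoff causes no difficulty, because moving $x$ by one step adds or removes $O(\ell)$ terms of size $O(\ell^{-3})$.

**Proposition 5.** *There is an absolute $c_1>0$ such that, for every finite set $\mathcal S$ of tiles,*

$$
\tilde{\mathbb E}\exp\Big(\frac{c_1}{\zeta}\sum_{Q\in\mathcal S}W_Q\Big)\le2^{|\mathcal S|}. \tag{8}
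$$

*Consequently, the last term of (6) is $O(|\mu|\ell^{-1-b}+|\mu|^3\ell)$.*

*Proof.* Given the grid, $\|X_Q\|_\psi\lesssim|\mu|\ell$ by Lemma 4. Therefore $U_Q\ge0$ and

$$
U_Q=\tfrac12\langle X_Q^2\mid\text{grid}\rangle+O(|\mu\ell|^3).
$$

We have $|G_x|\lesssim1$. If $\|x-x'\|>2\rho+1$, then $E^x_\rho(G_xG_{x'})=0$. Otherwise $G_xG_{x'}$ is an even function on $B_{4\rho}(x)$. If $x$ is at distance $d$ from the grid, Lemma 2 shows that its conditional mean differs from $\langle G_xG_{x'}\rangle$ by $O(\rho d^{-1/2})$. The pairs omitted near the grid obey the same bound. Summing over the pairs,

$$
|U_Q-\tfrac12\mu^2\ell^2v(K)|\lesssim\mu^2\rho^3\ell^{3/2}+|\mu\ell|^3\lesssim\zeta .
$$

The terms $\Psi_n(x)-\langle\Psi_n\rangle$ contribute $O(|\mu|\ell^{1-a})$ to $Y_Q$. What remains, call it $Y_Q'$, consists of the $V_k(x)$ with $k>n_0$ and of the $G_x$ at the $O(\rho\ell)$ sites near the grid. By Lemma 4, for any signs,

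$$
\Big\|\sum_{Q\in\mathcal S}\pm Y_Q'\Big\|_\psi\lesssim|\mu|\ell\big(\rho^{-a}+(\rho/\ell)^{1/2}\big)|\mathcal S|^{1/2}\lesssim\zeta|\mathcal S|^{1/2}.
$$

Summing over the signs gives $\langle\exp(\sum_{\mathcal S}|Y_Q|/\zeta)\rangle\le C^{|\mathcal S|}$.

For $Z_Q$, replace $\sum_{x\in q}\sigma_x$ by $M_q=\sum_{x\in q}(\sigma_x-E^x_{\sqrt s}\sigma_x)$. By (4), this changes $Z_Q$ by $O(|\mu|\ell s^{-1/40})$, which is $O(\zeta)$. Lemma 1 and a sum over signs give

$$
\Big\langle\exp\Big(s^{-3/2}\sum_q|M_q|\Big)\Big\rangle\le C^{|\mathcal S|\ell^2/s^2},
$$

where $q$ runs over the squares in the tiles of $\mathcal S$. Jensen's inequality with the power $s^2/\ell^2$ then gives $\langle\exp(\sum_{\mathcal S}Z_Q/\zeta)\rangle\le C^{|\mathcal S|}$.

These functions depend only on $O(|\mathcal S|)$ tiles. For each tile, $\langle e^{2(X_Q-U_Q)}\mid\text{grid}\rangle\le C$. Two uses of the Cauchy–Schwarz inequality therefore give $\tilde{\mathbb E}\exp(\sum_{\mathcal S}W_Q/4\zeta)\le C^{|\mathcal S|}$. Another use of Jensen's inequality gives (8).

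By (7), the exponent in $\Xi_\Lambda$ has modulus at most $C\sum_{Q\subset\Lambda}W_Q$. Since $\zeta$ is small, (8) and Jensen's inequality give $|\ln\Xi_\Lambda|\lesssim\zeta|\Lambda|/\ell^2$. ∎

From now on, $\ell$ is a power of $2$ with $\ell\asymp\gamma^{-1+\omega}$. We put $\lambda=g/T$ and $K'=(J-\kappa_\ell g)/T$. In both theorems $\lambda\lesssim\gamma$, and

$$
0\le K'-K_cT_*/T\lesssim\gamma\ell^{-1/5}. \tag{9}
$$

### Proof of Theorem 2

All values of $K$ used here lie within $O(\gamma^{1-\eta})$ of $K_c$, which is less than $1/\ell$.

For an even $f$ on $B_r$, compare the averages at $K$ and $K_c$ through the plus box of radius $\ell^{1/3}$. By Lemma 2 and (3), they differ by $O(\|f\|_\infty r\ell^{-1/4})$. In $m$, the terms with $|z|>\ell^{1/8}$ have total size $O(\ell^{-1/40})$. In $v$, the function $G_x$ itself changes by $O(\rho^2/\ell)$. Hence

$$
|m(K)-m(K_c)|\lesssim\ell^{-1/40},\qquad|v(K)-v(K_c)|\lesssim\ell^{-1/5},\qquad|v(K_c)|\lesssim\rho^2 . \tag{10}
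$$

Write $\Delta f=f((1+\delta)K')+f((1-\delta)K')-2f(K')$. Apply (6) at the three points $(K,\mu)=(tK',t\lambda)$, with $t=1$ and $t=1\pm\delta$. Using (10), we obtain

$$
\delta^2C_\delta(T)=\Delta p_0+\lambda\,\Delta m+O\big(\gamma\delta\ell^{-1/40}+\gamma^2\delta^2\rho^2+\gamma^{2+\omega}\big). \tag{11}
$$

It remains to bound $\Delta m$. For this we apply (6) again, with the same $\ell$ and the larger couplings $\mu=\pm\gamma^{1-\omega/5}$. The left side of (6) is convex in $K$. Hence, for both signs,

$$
0\le\Delta p_0+\mu\,\Delta m+O(\gamma^{2+2\omega/5}).
$$

Since $\Delta p_0\lesssim\delta^2\ln(1/\gamma)$, it follows that

$$
\lambda|\Delta m|\lesssim\gamma^{\omega/5}\big(\delta^2\ln(1/\gamma)+\gamma^{2+2\omega/5}\big).
$$

As $\delta\ge\gamma^{1+\eta}$, every term of (11) other than $\Delta p_0$ is $O(\delta^2\gamma^\eta)$.

In the range considered, $|p_0'(K)-p_0'(K_c)|\lesssim\gamma^{1-\eta}\ln(1/\gamma)$. By (9), replacing $K'$ with $K_cT_*/T$ therefore changes $\Delta p_0$ by $O(\delta^2\gamma^\eta)$. This proves the first equality. The second follows by averaging Onsager's logarithm over the triangular window. ∎

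### Proof of Theorem 1

Take $K=K'$ and $\mu=\lambda$, so that $\zeta\lesssim\gamma^{3\omega}$. By (9), $K_c-K\gtrsim\gamma^{1+\eta}$.

Group the tiles into $L\times L$ *blocks*, labelled by $u\in\mathbb Z^2$, where $L\asymp\gamma^{-1-\omega/4}$ is a multiple of $3\ell$. Two blocks are adjacent if $\|u-u'\|=1$. Put $d_{uu'}=(1+\|u-u'\|)^{-3}$. The following lemma is proved in the Appendix.

**Lemma 6.** *For each $A\ge1$ there is $\theta_0$ with the following property. Let $0\le K<K_c$, $\theta\ge\theta_0$ and $L^3e^{-(K_c-K)L/7}\le1/\theta_0$. Consider finitely many complex functions $X_i$. Each is attached to a finite set $S_i$ of blocks, and depends only on the spins in $S_i$ and the adjacent blocks. Each $S_i$ is connected or is a pair, and a disconnected pair carries at most one term. Suppose there are functions $\mathcal W_u\ge0$ such that:*

- *(a) $\tilde{\mathbb E}\exp(4\sum_{u\in S}\mathcal W_u)\le A^{|S|}$ for every finite $S$;*
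- *(b) $\sum_{i:\,u\in S_i}\theta^{|S_i|}|X_i|\le\mathcal W_u$ for every $u$;*
- *(c) $\theta^2|X_i|\le d_{uu'}\min(\mathcal W_u,\mathcal W_{u'})$ if $S_i=\{u,u'\}$ is disconnected.*

*Then $\tilde{\mathbb E}\exp\sum_iX_i$ is nonzero and has a logarithm of modulus at most $|\bigcup_iS_i|$. This logarithm is analytic in any parameters on which the $X_i$ depend analytically, as long as these bounds hold uniformly.*

The condition on $L$ holds for small $\gamma$, because $(K_c-K)L\gtrsim\gamma^{\eta-\omega/4}$.

Let $\Lambda$ be a square made of blocks. Attach to a block $u$ its terms $Y_Q$ and its internal long pairs. Attach to $\{u,u'\}$ the long pairs joining these two blocks. For the latter terms, (7) applies with a constant $O(d_{uu'})$, from either side. Thus (b) and (c) hold with

$$
\theta=\gamma^{-\omega/5},\qquad\mathcal W_u=C\Big(1+\theta^2\sum_{Q\subset u}W_Q\Big).
$$

A block contains $L^2/\ell^2\asymp\gamma^{-5\omega/2}$ tiles, so

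$$
\theta^2\zeta L^2/\ell^2\lesssim\gamma^{\omega/10}.
$$

Hence (8) and Jensen's inequality give (a) with an absolute constant $A$.

Now keep $\tilde\nu$ fixed and add three complex perturbations to the exponent:

- $z_1$ times the nearest neighbor interaction;
- $z_2$ times the dipolar interaction;
- $z_3$ times the sum of the $N\mathbb Z^2$-translates of an arbitrary local function $f$.

Each translate of $f$ is attached to a connected set of blocks of bounded size. For $z$ in a small polydisc independent of $\Lambda$, the constant term in $\mathcal W_u$ absorbs all these changes.

The functions $|\Lambda|^{-1}\ln\Xi_\Lambda(z)$ are therefore analytic and uniformly bounded in that polydisc. For real $z$ they converge, as in (6), to the perturbed pressure minus a constant. By Vitali's theorem, the pressure is analytic at $z=0$. Taking $f=\sigma_0$ and $N=1$ gives the first assertion.

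Every $N\mathbb Z^2$-invariant Gibbs state defines a tangent to the pressure [17, Ch. 16]. Differentiability in $z_3$ forces all these states to give $f$ the same mean. Since $f$ and $N$ are arbitrary, there is at most one periodic Gibbs state. Existence is standard. ∎

## 5. Previous results revisited

The simulations of [1] were made at $J=8.9\,g$. Our threshold $\gamma_0$ is very small, and we make no claim at that coupling. We regard the peak of Theorem 2 as the continuation of their broad maximum to large $J$. This identification is an interpretation and not a theorem.

The orientational parameter $O$ of [1, 2] compares the numbers of horizontal and vertical domain walls. In the range of Theorem 1, the unique periodic state is ergodic and invariant under quarter turns. The two kinds of wall have the same positive density, so $O$ vanishes. There is no periodic striped state in this range, and the susceptibility is finite.

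The Onsager temperature $J/K_c$ exceeds $T_*$ by $\kappa g/K_c\ge2g/K_c$. It therefore lies in the analytic range. By Theorem 2, the shift $\kappa g/K_c$ is also the exact first order displacement of the peak.

Theorem 2 constrains the part of the peak that Theorem 1 does not reach. A jump $q$ of the energy per site at temperature $T$ forces $C_\delta(T)\ge q/(T\delta)$. Any latent heat in the window of Theorem 2 is thus $O(g\gamma^\eta\ln(1/\gamma))$.

Scaling suggests that the true relative width of the peak is $\gamma^{4/3}$, because the dipolar term has dimension $7/4-1=3/4$. We have not proved this.

## 6. Conclusions

For all sufficiently small $g/J$, with the full dipolar interaction, we have established the following points.

1. The smoothed specific heat has a peak of height of order $\ln(J/g)$ at $T=(J-\kappa g)/K_c+o(g)$, with $\kappa$ given by (2).
2. Up to an error $o(1)$, this peak is the displaced Onsager curve, smoothed in the same way.
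3. The free energy is analytic and the periodic Gibbs state is unique from infinite temperature down to a distance $o(g)$ from the top of the peak. This includes the Onsager temperature.

We have not excluded a transition within $O(g\gamma^\eta)$ of $T_*$, and we have not located the stripe melting transition. Uniqueness is proved only among periodic states.

## Appendix

### Proof of Lemma 2

*Bounded densities at $K_c$.* We first recall the argument for

$$
\langle f\rangle_R^\tau\lesssim\langle f\rangle\qquad\text{for }f\ge0\text{ supported in }B_{R/2}. \tag{12}
$$

Prescribe $\tau$ outside $B_R$ and $\tau'$ in $B_{R/2}$. The partition function of the annulus between them is a constant times the wired FK probability of an event $D$. This event says that no open path joins two prescribed spins of opposite signs.

Let $D_{\rm out}(\tau)$ and $D_{\rm in}(\tau')$ be the same condition for paths in the outer and inner thirds of the annulus. Then $D\subset D_{\rm out}\cap D_{\rm in}$. Conversely, these two events imply $D$ if both thirds contain a dual circuit. All these events are decreasing. By FKG and (I2), the probability of $D$ is comparable to the product of the probabilities of $D_{\rm out}(\tau)$ and $D_{\rm in}(\tau')$. The laws of $\tau'$ under different $\tau$ are therefore comparable, which proves (12).

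*Even functions at $K_c$.* Let $f$ be even on $B_r$, with $|f|\le1$ and $\langle f\rangle=0$, and let $R/r$ be large. Put $R'=\lfloor R/2\rfloor-1$ and $\chi=\operatorname{sign}E_{R'}f$. This is an even function of the spins at distance $R'+1$. By (12),

$$
|\langle f\rangle_R^\tau|\lesssim\langle|E_{R'}f|\rangle=\operatorname{Cov}(f,\chi).
$$

Let $r_i=2^ir$, and choose $N$ with $r_N\le R'<2r_N$. Let $A(i,j)$ be the event that two distinct FK clusters cross the annulus between $r_i$ and $r_j$. If $j\le i$, let it be the certain event.

For $0\le i\le N$, let $f_i$ be the mean of $f$ when the clusters formed by the edges in $B_{r_i}$ receive independent fair signs. Define $\chi_i$ in the same way from the edges outside $B_{r_i}$. Let $f_{N+1}$ and $\chi_{-1}$ be the means obtained from all edges, and put $f_{-1}=\chi_{N+1}=0$.

If at most one cluster meets both supports, evenness makes $f$ and $\chi$ conditionally independent. So, by (I3),

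$$
\operatorname{Cov}(f,\chi)=\sum_{i=0}^{N+1}\sum_{j=-1}^{N}\operatorname{Cov}_\phi(f_i-f_{i-1},\,\chi_j-\chi_{j+1})+O(2^{-N}).
$$

An increment can be nonzero only if the added edges merge two clusters that meet the relevant support. Thus the first increment vanishes outside $A(0,i-1)$, and the second vanishes outside $A(j+2,N)$. Their $L^1$ norms are $O(2^{-i})$ and $O(2^{j-N})$.

If $j>i$, (I3) bounds the covariance by $C2^{i-j}2^{-i}2^{j-N}$. If $j\le i$, the product of the increments vanishes outside $A(0,i-1)\cap A(i+2,N)$, which has probability $O(2^{-N})$. The product of their means is also $O(2^{-N})$. The sum is therefore $O(N^22^{-N})$.

Let $\Theta_K(r,R)$ be the supremum of $\operatorname{osc}_Rf/(\sup f-\inf f)$ over nonconstant even $f$ on $B_r$. We have shown that

$$
\Theta_{K_c}(r,R)\lesssim(r/R)\ln^2(2R/r). \tag{13}
$$

*Other values of $K$.* Put $a'=a/10$. At $K_c$, telescope each $\varepsilon_x$ in $B_R$ over dyadic radii, up to its distance from the boundary. By (13) and Lemma 1, under any boundary condition the energy in $B_R$ equals a constant plus $X+O(R^{1+a'})$, where $\|X\|_\psi\lesssim R^{1+a'}$. The measures at $K$ and $K_c$ thus differ in total variation by $O(|K-K_c|R^{1+a'})$. Therefore

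$$
\Theta_K(r,R)\le\Theta_{K_c}(r,R)+C|K-K_c|R^{1+a'}.
$$

By (13), we can fix $M$ such that $\Theta_{K_c}(r+1,Mr)\le\frac12M^{-1+a'}$ for all $r$. We also have $\Theta_K(r,R)\le\Theta_K(r,r')\Theta_K(r'+1,R)$. Multiplying over scales gives

$$
\Theta_K(r,R)\lesssim(r/R)^{1-a'}
$$

whenever $|K-K_c|R^{1+a'}$ is below a small constant.

If $|K-K_c|\le R^{-1+a'}$, use this bound at a radius equal to a small multiple of $R^{1-2a'}$. The lemma follows; it is trivial when $r$ exceeds that radius. If $K<K_c-R^{-1+a'}$, the case $r>R/2$ is trivial. For $r\le R/2$, monotone coupling and (I4) give the bound $CR^3e^{-R^{a'}/3}$. ∎

### Proof of Lemma 3

Here $K=K_c$ and $n=|z_1|+|z_2|$. We assume first that $R\ge Cn^6$, with $C$ large.

*The Kac–Ward matrix.* Encode the spins in $B_R$ by their domain walls, drawn as if the exterior were plus. Under the boundary condition $\tau$, these form an even subgraph of a dual square, with weight $\prod x_e$. Interior edges have $x_e=x=\sqrt2-1$. A boundary edge facing the exterior site $y$ has $x_e=x^{\tau_y}$. Let $Z_\tau$ be the total weight, and let $Z_\tau(u,v)$ be the total weight of the edge sets whose odd vertices are $u$ and $v$.

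Let $A_\tau$ be the real antisymmetric Kac–Ward matrix $\widehat{\mathrm K}$ of [18], indexed by oriented edges. Its entry $(e,\bar e)$ is $\pm1$. Its entry for distinct edges with a common origin is $\pm(x_ex_{e'})^{1/2}$, and its other entries vanish. Theorems 1.1 and 1.2 of [18] hold for arbitrary weights. They state that $\operatorname{Pf}A_\tau=\pm Z_\tau$, and that $Z_\tau A_\tau^{-1}(e,e')$ is a signed sum of the weights of the configurations with defects at $e$ and $e'$. In particular, for distant interior edges ending at $u$ and $v$,

$$
|A_\tau^{-1}(e,e')|\lesssim Z_\tau(u,v)/Z_\tau . \tag{14}
$$

Multiplying the entries $(e,\bar e)$ and $(\bar e,e)$ by a number multiplies the weight of the subgraphs avoiding $e$ by that number. This is seen by rescaling the two rows and columns, and it has two consequences.

First, the probability that $e$ is absent equals $A_\tau(e,\bar e)A_\tau^{-1}(\bar e,e)$. Second, let $M$ be twice the restriction of $A_\tau$ to the entries $(e,\bar e)$ of the edges crossing a shortest path from $0$ to $z$. Then

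$$
(\langle\sigma_0\sigma_z\rangle_R^\tau)^2=\det(1-MA_\tau^{-1}). \tag{15}
$$

Choose the phases in [18] to depend only on the direction of an edge. Away from the boundary, $A_\tau$ is then a translation invariant operator on functions $\mathbb Z^2\to\mathbb R^4$. Up to unitary factors, its symbol is the usual $4\times4$ Kac–Ward matrix $1-xT(k)$, with determinant

$$
(1+x^2)^2-2x(1-x^2)(\cos k_1+\cos k_2)=2x(1-x^2)(2-\cos k_1-\cos k_2).
$$

By Cramer's rule, each component of a local solution of $A_\tau f=0$ is discrete harmonic. The matrix $T(0)$ is circulant, with double eigenvalues $1\pm\sqrt2$. So the constant solutions form a two dimensional space $\mathcal N$.

*The effect of the boundary.* The difference $h=A_\tau^{-1}-A_+^{-1}$ is antisymmetric. In the interior it solves the homogeneous equation in each variable.

Take $e$ in $B_{R/8}$ and $e'$ at distance $R/4$ from the origin. Adding, modulo two, a path from $u$ to $v$ shows that the ratio in (14) is the mean of $\prod x^{\sigma_y\sigma_{y'}}$, the product being over the bonds that cross the path. This is a positive function in $B_{R/2}$. By (12), Kramers–Wannier duality and (I1), its mean is $O(R^{-1/4})$.

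The maximum principle gives $|h|\lesssim R^{-1/4}$ when both arguments lie in $B_{R/8}$. By the gradient estimate for harmonic functions, the differences of $h$ in $B_{R/16}$ are $O(R^{-5/4})$.

Consider the antisymmetric $4\times4$ matrix of values of $h$ at one vertex next to the origin. By the equation, its rows and columns lie within $O(R^{-5/4})$ of $\mathcal N$. Antisymmetric forms on $\mathcal N$ are multiples of a single form. Hence, within distance $n+2$ of the origin,

$$
h=t_\tau h^0+O(nR^{-5/4}), \tag{16}
$$

where $t_\tau$ is a scalar and $h^0$ is a fixed kernel depending only on the directions of the two edges.

The mean of $\varepsilon_0$ is affine in $A_\tau^{-1}$. So

$$
\langle\varepsilon_0\rangle_R^\tau-\langle\varepsilon_0\rangle_R^+=\alpha t_\tau+O(R^{-5/4})
$$

with a constant $\alpha$. By (I1), $\operatorname{osc}_R\varepsilon_0\gtrsim1/R$, and so $\alpha\ne0$. Lemma 2 now gives $|t_\tau|\lesssim R^{-3/4}$.

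*The pair correlation.* By (15),

$$
(\langle\sigma_0\sigma_z\rangle_R^\tau)^2=(\langle\sigma_0\sigma_z\rangle_R^+)^2\det(1-Nh),\qquad N=M+M(A_+-M)^{-1}M .
$$

The matrix $N$ is supported on $2n$ indices. Up to phases, $A_+-M$ is the Kac–Ward matrix with negative weights on the edges crossing the path. Its Pfaffian has modulus $Z_+\langle\sigma_0\sigma_z\rangle_R^+\gtrsim Z_+n^{-1/4}$. Moreover $Z_+(u,v)\le Z_+$, since this ratio is a spin correlation of the dual model. Theorem 1.2 of [18] therefore bounds the entries of $N$ by $Cn^{1/4}$.

The trace norm of $Nh$ is thus $O(n^{17/4}R^{-3/4})$, which is small. By Lemma 2 and (I1), $\langle\sigma_0\sigma_z\rangle_R^\tau$ is positive, so we may expand the positive square root of the determinant. Using (16), we find a number $c_R=O(n^{9/4})$, independent of $\tau$, with

$$
\operatorname{osc}_R(\sigma_0\sigma_z-c_R\varepsilon_0)\lesssim n^9R^{-5/4}.
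$$

For $R\le R'\le2R$, monotonicity of the oscillation and $\operatorname{osc}_{R'}\varepsilon_0\gtrsim1/R$ give $|c_R-c_{R'}|\lesssim n^9R^{-1/4}$. So $c_R$ converges at this rate to a limit $c(z)$. Lemma 2 then gives $\operatorname{osc}_RF_z\lesssim n^9R^{-6/5}$. For $R<Cn^6$, the bound stated in the lemma is trivial.

Together with (I1), this bound identifies $c(z)$ with the limit in (2). Griffiths' inequality gives $c(z)\ge0$, and symmetry gives $c(z)=1$ for $|z|=1$.

Finally, condition outside the two boxes of radius $\|z\|/3$ around $0$ and $z$. By (I1) and Lemma 2, $\operatorname{osc}_R(\sigma_0\sigma_z)\lesssim|z|^{3/4}R^{-1+a}$. Choosing $R\asymp|z|^{100}$ gives $c(z)\lesssim|z|^{3/4+100a}\lesssim|z|^{4/5}$. ∎

### Proof of Lemma 6

*Construction from independent variables.* Consider the grid of spacing $L$ and its translates by $(L/3,L/3)$ and $(2L/3,2L/3)$. A *sweep* has three stages, one for each grid. In each stage, the interiors of the squares are resampled from their conditional Ising laws. We do this monotonically, using independent uniform variables attached to the sites. A sweep preserves $\nu$. Its output in a block depends only on the input and the variables within three blocks.

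Call a block *bad* for a sweep if the all plus and all minus inputs give different outputs there. Every site $y$ is at distance at least $L/6$ from one of the three grids. Start from all plus. Just after the corresponding stage, the mean of $\sigma_y$ is at most $\langle\sigma_0\rangle^+_{L/7}$.

Later stages cannot increase this mean, by the censoring argument of Peres and Winkler [19]. Indeed, in a large finite box the density relative to equilibrium starts as an increasing function and remains so. By FKG, each update then lowers the mean of every increasing function. By symmetry and (I4), a block is bad with probability $q\lesssim L^3e^{-(K_c-K)L/7}$.

Run independent sweeps at times $-1,-2,\dots$. To determine the output in a block, inspect the variables of the last sweep within distance three. If the block is bad, repeat the procedure for those neighboring blocks at the preceding time. For small $q$ this exploration ends almost surely, as shown below, and it produces a sample of $\nu$. Resampling each $Q^\circ$ with one more independent variable produces a sample of $\tilde\nu$.

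Let $\mathcal C_u$ be the set of blocks inspected in order to determine the spins of $u$ and its neighbors. It is connected and contains $u$. Put $\mathcal C(S)=\bigcup_{u\in S}\mathcal C_u$. The event $\{\mathcal C(S)=P\}$ is determined by the variables in $P$. On that event, so are the spins in $S$ and the adjacent blocks.

If $|\mathcal C(S)|\ge C_1(|S|+j)$, with $C_1$ a suitable absolute constant, the exploration has met at least $j$ bad space-time points. The first $j$ of them form a set each of whose components contains a starting point. There are at most $C^{|S|+j}$ such sets. Badness has a finite range of dependence, so each set is entirely bad with probability at most $q^{j/49}$. Thus

$$
\mathbb P\big(|\mathcal C(S)|\ge C_1(|S|+j)\big)\le C^{|S|+j}q^{j/49}. \tag{17}
$$

*The expansion.* Put $f_i=e^{X_i}-1$ and expand $\prod_i(1+f_i)$. Link two indices if the sets $\mathcal C(S_i)$ intersect. For a set $I$ of indices, write $S(I)=\bigcup_{i\in I}S_i$. By independence, $\tilde{\mathbb E}\exp\sum_iX_i$ is the partition function of a gas of disjoint finite sets $P$ of blocks, with activities

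$$
w(P)=\sum_{I\neq\emptyset}\mathbb E\Big[\prod_{i\in I}f_i\;;\ I\text{ is connected by links},\ \mathcal C(S(I))=P\Big].
$$

Fix $S=S(I)$ and a root in $P$. By convexity,

$$
\prod_{i\in I}|f_i|\le\theta^{-|S|}\prod_{i\in I}\big(e^{\theta^{|S_i|}|X_i|}-1\big).
$$

On the event above, $P$ has a spanning tree whose edges are adjacent pairs of blocks or disconnected pairs $S_i$ with $i\in I$. For an edge $\{u,u'\}$ of the second kind, let $u$ be the endpoint farther from the root. By (c) and convexity, its factor is at most $d_{uu'}e^{\mathcal W_u}$. Each block of $S$ is used in this way at most once. For an adjacent pair, $1=8d_{uu'}$.

By (b), the sum over all the remaining indices is at most $\exp\sum_{u\in S}\mathcal W_u$. Let $\mathcal T(P)$ be the sum of $\prod d_{uu'}$ over the spanning trees of $P$. The Cauchy–Schwarz inequality and (a) give

$$
|w(P)|\le8^{|P|}\,\mathcal T(P)\sum_{\emptyset\ne S\subset P}\big(\sqrt A/\theta\big)^{|S|}\,\mathbb P\big(\mathcal C(S)=P\big)^{1/2}.
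$$

If $|S|\ge|P|/2C_1$, the power of $\theta$ is small. Otherwise we use (17). In both cases, and after summing over at most $2^{|P|}$ sets $S$, we get

$$
|w(P)|\le\epsilon^{|P|}\mathcal T(P),
$$

where $\epsilon\to0$ as $\theta_0\to\infty$.

Since $\sum_{u'}d_{uu'}<\infty$, Cayley's formula bounds the sum of $\mathcal T(P)$ over the sets of $k$ blocks containing $u$ by $C^k$. For large $\theta_0$ we obtain

$$
\sum_{P\ni u}|w(P)|e^{|P|}\le1 .
$$

This is the Kotecký–Preiss condition [20]. It gives a convergent expansion of the logarithm, in which the clusters containing any given block contribute at most $1$. Every $P$ with $w(P)\ne0$ meets $\bigcup_iS_i$, and the lemma follows. ∎
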